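\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\HH{\mathbb{H}}
\def\PP{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\SL{\mathit{SL}}
\def\sA{\mathcal{A}}
\def\sG{\mathcal{G}}
\def\sL{\mathcal{L}}
\def\sM{\mathcal{M}}
\DeclareMathOperator{\ir}{ir}
\DeclareMathOperator{\er}{er}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[Invariant families of translation surfaces]{Invariant families of translation surfaces of high genus are crowded, not roomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how genus constrains the shape of a translation surface drawn from an arbitrary $\SL(2,\R)$-invariant probability measure. We prove that a unit area surface of genus $g\geq 2$ contains an embedded Euclidean disk of radius $r$ with probability at most $C/(gr^7)$, where $C$ is an absolute constant. The rate $1/g$ is optimal. We also show that the expected distance from a point to the nearest singularity is at most $Cg^{-1/4}$. Bounds of this kind were known for Masur--Veech measures. Ours hold on every orbit closure and use no classification. The estimate remains valid in infinite genus, where it excludes invariant measures and lattice Veech groups. The proof is a Hodge index argument on the family of curves over a Teichm\"uller disk.
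\end{abstract}

\maketitle

\section{Introduction}

In this paper, a {\em translation surface} is a connected Riemann surface $S$ carrying a holomorphic $1$-form which vanishes nowhere. (Given a form with zeros, we delete the zeros.) Integrating the form produces local coordinates $z$, unique up to additive constants, and with them a flat metric and an area measure $dA$. An {\em embedded disk} is the image of a closed Euclidean disk under an injective map to $S$ which is a translation in these coordinates.

Call $S$ {\em classical} if $S=\bar S\smallsetminus\Sigma$, where $\bar S$ is a closed Riemann surface, $\Sigma$ is finite, and the form extends holomorphically to $\bar S$. If $\bar S$ has genus $g$, the {\em complexity} of $S$ is
$$\nu(S)=2g-2+\#\Sigma .$$
For every other surface of finite area, in particular for one of infinite topological type, we put $\nu(S)=\infty$.

The group $G=\SL(2,\R)$ acts on unit area translation surfaces by changing the coordinates linearly. Its invariant probability measures describe which surfaces are seen along typical Teichm\"uller trajectories. For a single surface, high complexity says nothing about the size of embedded disks, since all the topology can be packed into a small region. We ask whether this can persist under renormalization. Can an invariant measure of very large genus, or of infinite genus, give definite weight to surfaces containing a disk of definite size?

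There are three obstacles to an answer.
\begin{enumerate}
\item In a stratum the ergodic invariant measures are affine \cite{EM}, but there is no list of them, and no formula for their volumes.
\item The usual recurrence and isolation estimates have constants which depend on the stratum.
\item For disconnected surfaces the answer is yes: take a random torus and an independent random surface of genus $g$, each of area $\frac12$. So a negative answer has to use connectedness, however weakly the parts of the surface are joined.
\end{enumerate}

Our main result gives a negative answer with a universal constant. Invariant measures on surfaces of arbitrary type are defined in \S\ref{sect:measures}. They include all $G$-invariant probability measures on strata.

\begin{theorem}[Large disks are rare]
\label{thm:main}
There is an absolute constant $C$ with the following property. Let $1\leq\nu<\infty$, and let $\mu$ be an invariant probability measure on unit area translation surfaces of complexity at least $\nu$. Then for every $r>0$ and every integer $N\geq1$,
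$$\mu\{S:\ S\text{ contains $N$ disjoint embedded disks of radius }r\}\leq\frac{C}{\nu\,N^{3/2}\,r^{7}} .$$
\end{theorem}

Theorem \ref{thm:main} is proved in \S\ref{sect:disks}. The dependence on $\nu$ cannot be improved, as we check in \S\ref{sect:examples}:

\begin{proposition}[The rate is sharp]
\label{prop:sharp}
For every $g\geq2$ there is an invariant probability measure on unit area surfaces of genus $g$ and complexity $\nu=2g-1$ for which an embedded disk of radius $\frac14$ exists with probability at least $1/\nu$.
\end{proposition}

Letting $N$ vary, we can control the geometry near a typical point.

\begin{theorem}[Singularities are nearby]
\label{thm:distance}
Let $\mu$ be an invariant probability measure on unit area classical surfaces of complexity $\nu\geq1$. Then
$$\int\!\!\int_S\dist(x,\Sigma)\,dA(x)\,d\mu(S)\leq C\nu^{-1/4},$$
where $C$ is an absolute constant.
\end{theorem}

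We do not claim that the exponent $\frac14$, or the powers of $N$ and $r$ in Theorem \ref{thm:main}, are optimal. The $t$-neighborhood of $\Sigma$ has area at most $\pi\nu t^2$, so the integral above is at least a constant times $\nu^{-1/2}$. We do not know whether that is always its order of magnitude.

Since the measure in Theorem \ref{thm:main} is arbitrary, the theorem applies to every closed surface, whatever its orbit closure may be. Write $g^t$ for the Teichm\"uller flow and $k_\theta$ for rotation by $\theta$.

\begin{corollary}[Teichm\"uller trajectories]
\label{cor:trajectories}
Let $S$ be obtained from any unit area abelian differential of genus $g\geq2$ by deleting its zeros. For almost every $\theta$ and every $r>0$, the set of times $t\geq0$ at which $g^tk_\theta S$ contains an embedded disk of radius $r$ has upper density at most $C/(gr^7)$, where $C$ is an absolute constant.
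\end{corollary}

The {\em Veech group} $V(S)$ is the group of $A\in G$ for which $AS$ is translation equivalent to $S$. Fix a Haar measure on $G$. For a lattice $\Gamma\subset G$, let $n(\Gamma)$ count the elements of $\Gamma$ with operator norm at most $4$.

\begin{corollary}[One disk bounds the genus]
\label{cor:lattice}
Let $S$ be a unit area translation surface containing an embedded disk of radius $r$, and suppose $V(S)$ contains a lattice $\Gamma$. Then
$$\nu(S)\leq C\,n(\Gamma)\,\mathrm{vol}(G/\Gamma)\,r^{-7},$$
where $C$ is an absolute constant. Given $\Gamma$ and $r$, only finitely many such surfaces, of all topological types together, have $V(S)=\Gamma$.
\end{corollary}

Finally, we may let $\nu$ tend to infinity in Theorem \ref{thm:main}. This limiting case concerns a question recorded by Bowman \cite{Bowman} and by Hooper and Trevi\~no \cite[\S2]{HT}.

\begin{corollary}[Infinite type]
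\label{cor:infinite}
Every invariant probability measure on unit area translation surfaces is carried by classical surfaces. In particular, the Veech group of a finite area surface of infinite topological type is never a lattice.
\end{corollary}

Theorem \ref{thm:distance} and the three corollaries are proved in \S\ref{sect:proofs}.

\subsection*{Idea of the proof}
The surfaces in the Teichm\"uller disk of $S$ are the fibers of a complex surface $X_S$. The flat area form extends to a closed $(1,1)$-form $\beta$ on $X_S$ with $\beta\wedge\beta=0$. The hyperbolic metrics on the fibers give a K\"ahler form. On average, its volume is at least a multiple of $\nu$, while its pairing with $\beta$ is bounded. As in the Hodge index theorem, it follows that $\beta$ is within $O(\nu^{-1/2})$ of a form $dd^c\psi$.

Now $\beta$ vanishes along each disk traced out by a point of $S$ under affine deformation. So $\psi$ is almost harmonic along these disks, and invariance of the measure then forces the differences $\psi(x)-\psi(x')$ to be almost constant along them. A local computation shows that this is incompatible with $dd^c\psi\approx\beta$ on an embedded Euclidean disk.

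\section{Context on flat surfaces of large and infinite genus}

The model for Theorem \ref{thm:main} is the random Minkowski theorem of Athreya and Margulis \cite{AM}. It says that the nonzero vectors of a random planar lattice of density $\nu$ miss a given set of positive area with probability $O(1/\nu)$. Its proof rests on a second moment computation, for which we have no substitute on a general orbit closure.

For Masur--Veech measures, much is known in large genus. Masur, Rafi and Randecker \cite{MRR} bounded the expected radius of the largest immersed disk by $20\sqrt{\log g/g}$ for large $g$, in any stratum. Bowen, Rafi and Vallejos \cite{BRV} identified the local limit of a Masur--Veech random surface. For those measures these results are more precise than ours. They depend on volume asymptotics and on surgeries which move a surface within or between strata. Such surgeries do not respect a smaller orbit closure, and it is noted in \cite{MRR} that the bound there gives no information even on hyperelliptic components.

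For general invariant measures, the basic results are those of Eskin and Mirzakhani \cite{EM} and of Eskin, Mirzakhani and Mohammadi \cite{EMM}, which concern one stratum at a time. Across all genera, Smillie and Weiss \cite{SW1} showed that only finitely many affine classes of unit area surfaces have {\em all} their triangles of area above a given positive bound. They also showed that a lattice is the Veech group of only finitely many unit area surfaces in a {\em fixed} stratum \cite{SW2}. Corollary \ref{cor:lattice} asks for a single large disk and does not fix the stratum.

In infinite type, finite area surfaces with non-elementary Veech groups were built by Chamanara \cite{Chamanara} and Hooper \cite{Hinf}. Trevi\~no \cite{Trevino} proved that recurrence modulo the Veech group implies ergodicity of the translation flow, and Hooper and Trevi\~no \cite{HT} extended this to random finite covers. A lattice Veech group would make these criteria apply in almost every direction. Lattices do occur when the area is infinite \cite{PSV}.

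Our tools come from several places. Intersection theory over Teichm\"uller curves is well established; see \cite{Bainbridge,CM}. The form $\beta$ is the analog of the Betti form on a family of abelian varieties, as used in \cite{CGHX}. The curvature of the fiberwise hyperbolic metric was studied by Wolpert \cite{Wolpert} and Schumacher \cite{Schumacher}, and we work with it in Bers' coordinates \cite{Bers}. The argument of \S\ref{sect:exact} is in the tradition of Gromov's $L^2$ Hodge theory \cite{Gromov} and of the Hodge index theorem for harmonic currents of Forn\ae ss and Sibony \cite{FS}. We also use mass transport in the hyperbolic plane \cite{BS}, and a truncation familiar from elliptic equations with $L^1$ data \cite{BG}.

\section{Background on translation surfaces}
\label{sect:background}

The letter $C$ denotes an absolute constant whose value may change from line to line.

\subsection{The hyperbolic metric}
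Let $S$ have unit area and $\nu(S)\geq1$. A square integrable holomorphic $1$-form extends across a puncture. So if $S$ is conformally a closed surface with finitely many punctures, then it is classical. Every other Riemann surface is hyperbolic with infinite hyperbolic area. In all cases, then, $S$ has a complete conformal metric $\rho\,|dz|$ of curvature $-4$, and
\begin{equation}
\label{eq:GB}
(\log\rho)_{z\bar z}=\rho^2,\qquad \int_S\rho^2\,dA=\tfrac{\pi}{2}\,\nu(S).
\end{equation}
Let $\ir(x)$ and $\er(x)$ be the suprema of the radii of the immersed and the embedded Euclidean disks centered at $x$. On a classical surface $\ir(x)=\dist(x,\Sigma)$. The Schwarz lemma gives
\begin{equation}
\label{eq:schwarz}
\rho(x)\leq1/\ir(x).
\end{equation}

\subsection{Invariant measures}
\label{sect:measures}
Let $\sM$ be the space of all pointed translation surfaces, with Hooper's immersive topology \cite{Himm}. The group $G$ acts continuously on $\sM$. An {\em event} is a Borel subset of $\sM$ whose membership does not depend on the basepoint. A probability measure $\mu$ on the events is {\em invariant} if $\mu(A\sA)=\mu(\sA)$ for each event $\sA$ and each $A\in G$. We write $\E$ for integration over $S$ with respect to $\mu$.

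There are two main examples. One is a $G$-invariant probability measure on a stratum. The other is the distribution of $AS$, where $V(S)$ contains a lattice $\Gamma$ and $A\Gamma$ is Haar distributed in $G/\Gamma$.

The quantities we average are measurable, since they are obtained from the flat structure by solving elliptic boundary value problems on compact pieces, taking limits, differentiating and integrating. Beyond this, the topology of $\sM$ plays no role.

\subsection{The family over a Teichm\"uller disk}
For $\lambda$ in the unit disk $\D$, let $S_\lambda$ be $S$ with the coordinates $(z+\lambda\bar z)/\sqrt{1-|\lambda|^2}$. Up to rotation, these are the surfaces in the $G$-orbit of $S$. Give
$$X_S=S\times\D$$
the complex structure with local holomorphic coordinates $(\zeta,\lambda)$, where $\zeta=z+\lambda\bar z$. The fiber over $\lambda$ is $S_\lambda$, and each {\em leaf} $\{x\}\times\D$ is a holomorphic curve. The $(1,0)$-forms are spanned by
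$$e_1=\frac{dz+\lambda\,d\bar z}{\sqrt{1-|\lambda|^2}}\qquad\text{and}\qquad e_2=\frac{d\lambda}{1-|\lambda|^2}.$$
We write a real $(1,1)$-form as $\eta=\frac i2\sum\eta_{jk}\,e_j\wedge\bar e_k$, where $(\eta_{jk})$ is Hermitian. The forms
$$\beta=\tfrac i2\,e_1\wedge\bar e_1=\tfrac i2\,dz\wedge d\bar z\qquad\text{and}\qquad\omega=\tfrac i2\,e_2\wedge\bar e_2$$
are closed and nonnegative, and $\beta\wedge\beta=0$.

Put $d^c=\frac i4(\bar\partial-\partial)$, so that $dd^c=\frac i2\partial\bar\partial$. Let $\sL=(1-|\lambda|^2)^2\partial_\lambda\partial_{\bar\lambda}$ be the Laplacian along the leaves. For a smooth real function $\psi$ we have $(dd^c\psi)_{22}=\sL\psi$. At $\lambda=0$, with derivatives taken in the product coordinates $(z,\lambda)$,
\begin{equation}
\label{eq:hessian}
(dd^c\psi)_{11}=\psi_{z\bar z},\qquad(dd^c\psi)_{21}=\psi_{\lambda\bar z}-\psi_z,\qquad(dd^c\psi)_{22}=\psi_{\lambda\bar\lambda}.
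\end{equation}
The diagonal entries come from restricting to a fiber and to a leaf. The middle entry is the derivative $\partial_\lambda$, along the leaf, of $\psi_{\bar\zeta}=(\psi_{\bar z}-\lambda\psi_z)/(1-|\lambda|^2)$.

An affine homeomorphism $S\to S'$ with derivative $A\in G$ induces a biholomorphism $X_S\to X_{S'}$. It is the product of the given map with a M\"obius transformation of $\D$ depending only on $A$, and every M\"obius transformation of $\D$ arises in this way. It preserves $\beta$, $\omega$ and the flat metrics on the fibers. A function or form, defined measurably on all the $X_S$, is {\em natural} if these biholomorphisms preserve it.

For a natural function $\xi$ which is nonnegative or integrable, define
$$\langle\xi\rangle=\E\int_S\xi(x,0)\,dA(x).$$
We use the same notation for functions defined only over $\lambda=0$. Since $\mu$ is invariant, the distribution of $\xi(x,\lambda)$, for random $S$ and $x$, is the same for all $\lambda$. Therefore
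\begin{equation}
\label{eq:average}
\E\int_{X_S}\varphi(\lambda)\,\xi\;\beta\wedge\omega=\langle\xi\rangle\int_\D\varphi\,\omega
\end{equation}
for every integrable $\varphi\geq0$. The same holds for natural functions of two points in a fiber.

We will twice use Jensen's formula along a leaf. With $\sG(\lambda)=\frac2\pi\log^+\frac1{2|\lambda|}$, it reads
\begin{equation}
\label{eq:jensen}
\frac1{2\pi}\int_0^{2\pi}q\big(\tfrac12e^{i\theta}\big)\,d\theta-q(0)=\int_\D\sG\,(\sL q)\,\omega .
\end{equation}
This holds for smooth $q$ on $\D$, and for continuous $q$ such that the distribution $\sL q$ is bounded below.

\section{K\"ahler metrics over Teichm\"uller disks}
\label{sect:kahler}

In this section all surfaces have unit area and complexity at least one. In \S\ref{sect:theta} we build a natural complete K\"ahler metric on $X_S$. In \S\ref{sect:stokes} we explain how to integrate by parts on average.

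\subsection{A complete metric}
\label{sect:theta}
Let $\rho(x,\lambda)$ be the density of the hyperbolic metric of $S_\lambda$ with respect to its flat metric, and let $u=\log\rho$. This is a natural function.

\begin{lemma}
\label{lem:complete}
The function $u$ is smooth. There is an absolute constant $C_1\geq1$ such that
$$\Theta=dd^cu+C_1\omega$$
is a complete K\"ahler metric on $X_S$, with $\Theta\geq\omega$ and $\Theta_{11}=\rho^2$.
\end{lemma}

\begin{proof}
By naturality it suffices to work near a point over $\lambda=0$, with bounds independent of the point and the surface. Identify the universal cover of $S$ with the upper half plane $\HH$, so that the point lifts to $i$. Let $z:\HH\to\C$ be the developing map and put $b=\overline{z'}/z'$. Then $|b|=1$, and $\zeta$ has Beltrami coefficient $\lambda b$.

For $\lambda,\kappa\in\D$, let $W^{\lambda,\kappa}$ be the quasiconformal homeomorphism of the sphere fixing $0,1,\infty$ whose Beltrami coefficient is $\lambda b(t)$ on $\HH$ and $\kappa\,\overline{b(\bar t)}$ on the lower half plane. By the Ahlfors--Bers theorem \cite{AB}, $W^{\lambda,\kappa}(t)$ is jointly continuous, and holomorphic in $(\lambda,\kappa)$ for fixed $t$. For fixed $(\lambda,\kappa)$ its restriction to $\HH$ is locally a holomorphic function of $\zeta$. It is therefore holomorphic on $\tilde X_S\times\D$, where $\tilde X_S=\HH\times\D$ is the universal cover of $X_S$.

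Set $w=W^{\lambda,0}(t)$. The map $(w,\lambda)$ is injective and holomorphic, so it is a coordinate system on $\tilde X_S$. We may write $W^{\lambda,\kappa}(t)=H(w,\lambda,\kappa)$ with $H$ holomorphic. When $\kappa=\bar\lambda$, the map $W^{\lambda,\kappa}$ commutes with conjugation and preserves $\HH$, so it uniformizes the fiber over $\lambda$. The hyperbolic metric of that fiber is thus $e^v|dw|$, where
$$v(w,\lambda)=\log\frac{|H_w(w,\lambda,\bar\lambda)|}{2\,\mathrm{Im}\,H(w,\lambda,\bar\lambda)} .$$
This function is smooth. Also $v=u-\frac12\log(1-|\lambda|^2)+\log|\partial\zeta/\partial w|$, and the last term is pluriharmonic. Hence $u$ is smooth and $dd^cv=dd^cu+\frac12\omega$.

Normalized $K$-quasiconformal maps tend uniformly to the identity as $K\to1$. So there is an absolute $\delta>0$ such that $H$ is defined and satisfies $|H-w|<\frac1{10}$ whenever $|w-i|<\frac12$ and $|\lambda|,|\kappa|<\delta$. Consider the compact set
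$$Q=\{|w-i|\leq\tfrac14,\ |\lambda|\leq\tfrac\delta2\}.$$
By Cauchy's estimates, $v$ and its derivatives of order at most two are bounded on $Q$ by absolute constants. In particular $v_{w\bar w}=e^{2v}$ is bounded below there. For a large absolute $C_1$, the form $dd^cu+(C_1-1)\omega$ therefore dominates a fixed positive multiple of the Euclidean metric on $Q$.

It follows that $\Theta$ is K\"ahler and $\Theta\geq\omega$. It also follows that all $\Theta$-balls in $\tilde X_S$ of some fixed radius are relatively compact, which gives completeness. The formula for $\Theta_{11}$ is \eqref{eq:GB}.
\end{proof}

The fibers have $\Theta$-area $\frac\pi2\nu(S)$. Along the leaves, on the other hand, $\Theta$ is bounded on average.

\begin{lemma}
\label{lem:leaf}
For every invariant probability measure, $\langle\Theta_{22}\rangle\leq C_1$.
\end{lemma}

\begin{proof}
We have $\Theta_{22}=\sL u+C_1$. We would like to say that $\sL u$ has mean zero, but $u$ need not be integrable. So we compare it with $u_0=-\log\ir$, where $\ir(x,\lambda)$ is measured in $S_\lambda$.

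Let $Z_x\subset\C$ be the set of vectors $y$ for which $S$ has no straight segment starting at $x$ with holonomy $y$. It is bounded away from $0$, and it is nonempty by \eqref{eq:schwarz}. We have
$$u_0(x,\lambda)=\sup_{y\in Z_x}\Big(-\log|y+\lambda\bar y|+\tfrac12\log(1-|\lambda|^2)\Big).$$
Hence $u_0$ is continuous along leaves, $\sL u_0\geq-\frac12$, and $|u_0(x,\lambda)-u_0(x,0)|\leq1$ for $|\lambda|\leq\frac12$.

For $k\geq1$ let $u_k=\max(u,u_0-k)$. Then $\sL u_k+C_1\geq0$ on each leaf. By \eqref{eq:schwarz} we have $u_0-k\leq u_k\leq u_0$, so $|u_k(x,\lambda)-u_k(x,0)|\leq k+1$ for $|\lambda|\leq\frac12$. The random variables $u_k(x,\lambda)$ and $u_k(x,0)$ are identically distributed and have bounded difference. Their difference therefore has mean zero, as one sees by truncating both and using dominated convergence. Now \eqref{eq:jensen} gives
$$\E\int_S\Big(\int_\D\sG\,(\sL u_k+C_1)\,\omega\Big)dA=C_1\int_\D\sG\,\omega .$$
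The nonnegative distribution $\sL u_k+C_1$ agrees with $\Theta_{22}$ on the open subset $\{u>u_0-k\}$ of the leaf. These subsets increase to the whole leaf. Monotone convergence and \eqref{eq:average} finish the proof.
\end{proof}

\subsection{Integration by parts}
\label{sect:stokes}
Let $\Omega$ be any natural complete K\"ahler metric with $\Omega\geq\omega$. Its volume form is
$$dV=\tfrac12\,\Omega\wedge\Omega=J\,\beta\wedge\omega,\qquad\text{where }J=\det(\Omega_{jk}).$$
For a natural function $\xi$ write $[\xi]=\langle\xi J\rangle$. This is the mean integral of $\xi$ against $dV$ per unit area of $\D$. Norms of forms are taken with respect to $\Omega$. We say that a natural form $\tau$ is in $L^p$ if $[|\tau|^p]<\infty$.

For a real $(1,1)$-form $\eta$, let $\Lambda\eta$ be the sum of its two eigenvalues relative to $\Omega$. Then $|\eta|^2$ is the sum of their squares, and
\begin{equation}
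\label{eq:pointwise}
\eta\wedge\Omega=(\Lambda\eta)\,dV,\qquad\eta\wedge\eta=\big((\Lambda\eta)^2-|\eta|^2\big)\,dV.
\end{equation}
Put $\Delta\psi=\Lambda\,dd^c\psi$ and $|\partial\psi|^2=\Lambda(d\psi\wedge d^c\psi)$. These are one quarter of the Riemannian Laplacian and of the squared gradient.

\begin{lemma}
\label{lem:stokes}
Let $\tau$ be a smooth natural $3$-form, and write $d\tau=\xi\,dV$. If $\tau$ and $\xi$ are in $L^1$, then $[\xi]=0$.
\end{lemma}

\begin{proof}
Fix a nonnegative $\varphi\in C_c^\infty(\D)$ with $\int\varphi\,\omega=1$. Since $\Omega\geq\omega$, the norm $|d\varphi|$ is bounded. By \eqref{eq:average}, both $\varphi\tau$ and $d(\varphi\tau)$ are integrable on $X_S$ for almost every $S$. Gaffney's theorem \cite{Gaffney} says that Stokes' formula holds for such a form on a complete manifold. Thus
$$[\xi]=\E\int_{X_S}\varphi\,d\tau=-\E\int_{X_S}d\varphi\wedge\tau .$$
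Integrating $\tau$ over the fibers and taking the expectation gives a $1$-form on $\D$ which is invariant under all M\"obius transformations. Such a form is zero, so the right side vanishes.
\end{proof}

\begin{lemma}[Hodge identity]
\label{lem:hodge}
Suppose $\beta$ is in $L^2$. Let $\psi$ be a smooth natural real function with $\psi$ and $\Delta\psi$ in $L^2$. Then
$$[|\partial\psi|^2]=-[\psi\Delta\psi]\qquad\text{and}\qquad[|\beta-dd^c\psi|^2]=[(\Lambda\beta-\Delta\psi)^2].$$
\end{lemma}

\begin{proof}
We first show that $d\psi$ and $\gamma=dd^c\psi$ are in $L^2$. Take $\varphi$ as in the previous proof. By completeness, $X_S$ carries compactly supported $1$-Lipschitz functions $t_n\geq0$ which increase to $1$. Put $t=\varphi t_n$. Stokes' formula and \eqref{eq:pointwise} give
\begin{align*}
\int t^2|\partial\psi|^2dV&=-\int t^2\psi\,\Delta\psi\,dV-2\int t\psi\,dt\wedge d^c\psi\wedge\Omega,\\
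\int t^2|\gamma|^2dV&=\int t^2(\Delta\psi)^2dV+2\int t\,dt\wedge d^c\psi\wedge\gamma .
\end{align*}
Apply Cauchy--Schwarz to the last term in each line and absorb. With $Y=S\times\operatorname{supp}\varphi$, we get
$$\int t^2|\partial\psi|^2dV\leq C\int_Y\big(\psi^2+(\Delta\psi)^2\big)dV,\qquad\int t^2|\gamma|^2dV\leq C\int_Y\big(|\partial\psi|^2+(\Delta\psi)^2\big)dV.$$
Letting $n\to\infty$ and taking expectations shows that $d\psi$ and $\gamma$ are in $L^2$.

We may now apply Lemma \ref{lem:stokes} to $\psi\,d^c\psi\wedge\Omega$, which gives the first identity. We may also apply it to $d^c\psi\wedge(\gamma-2\beta)$. Since $\beta$ is closed and $\beta\wedge\beta=0$, the derivative of this form is $(\beta-\gamma)\wedge(\beta-\gamma)$. The second identity then follows from \eqref{eq:pointwise}.
\end{proof}

\section{The area form is nearly exact}
\label{sect:exact}

Let $\mu$ and $\nu$ be as in Theorem \ref{thm:main}. The next proposition produces a function $\psi$ with $dd^c\psi$ close to $\beta$. The parameters $\sigma$ and $\chi$ let us decide how the error is shared among the three entries in \eqref{eq:hessian}. This freedom is what yields the sharp rate $1/\nu$.

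\begin{proposition}
\label{prop:exact}
There is an absolute constant $C_2$ with the following property. Let $\sigma>0$. Let $\chi\geq0$ be a bounded smooth natural function which is constant on each fiber and has $\langle\chi\rangle=1$. Then there is a bounded smooth natural real function $\psi$ such that
\begin{align}
\big\langle\chi\,\mathbf 1_{\{\rho^2\leq\sigma\}}\,|\psi_{z\bar z}-1|^2\big\rangle&\leq C_2\,\sigma/\nu,\label{eq:fiber}\\
\big\langle\mathbf 1_{\{\rho^2\leq\sigma\}}\,|\psi_{\lambda\bar z}-\psi_z|^2\big\rangle&\leq C_2/\nu,\label{eq:mixed}\\
\big\langle|\sL\psi|\big\rangle&\leq C_2/\sqrt{\sigma\nu}.\label{eq:along}
\end{align}
\end{proposition}

\begin{proof}
{\bf The metric.} The form $\chi\omega$ is closed, because it is pulled back from $\D$. So
$$\Omega=\Theta+\sigma\beta+\chi\omega$$
is a natural complete K\"ahler metric, with $\Omega_{11}=\rho^2+\sigma$ and $\Omega_{22}=\Theta_{22}+\chi$. We use the notation of \S\ref{sect:stokes} for this metric. The forms $\Omega-\sigma\beta$ and $\Omega-(1+\chi)\omega$ are nonnegative. Taking their determinants gives
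\begin{equation}
\label{eq:det}
J\geq\sigma\,\Omega_{22}\qquad\text{and}\qquad J\geq(1+\chi)\,\Omega_{11}.
\end{equation}
Let $f=\Lambda\beta=|\beta|=\Omega_{22}/J$. By \eqref{eq:det} and Lemma \ref{lem:leaf},
\begin{equation}
\label{eq:f}
0\leq f\leq1/\sigma,\qquad[f]=\langle\Omega_{22}\rangle\leq C_1+1,\qquad[f^2]\leq(C_1+1)/\sigma.
\end{equation}

{\bf The function.} For $\epsilon>0$, let $R_\epsilon(p,p')$ be the minimal positive kernel of $(\epsilon-\Delta)^{-1}$ on $X_S$. It is symmetric, and $\epsilon\int R_\epsilon(p,p')\,dV(p')\leq1$. Define
$$h_\epsilon(p)=\epsilon\int R_\epsilon(p,p')f(p')\,dV(p')\qquad\text{and}\qquad\psi_\epsilon=-h_\epsilon/\epsilon .$$
These functions are natural and smooth. They satisfy $0\leq h_\epsilon\leq1/\sigma$ and $\Delta\psi_\epsilon=f-h_\epsilon$.

To see that they are in $L^2$, write $p=(x,\lambda)$ and $p'=(x',\lambda')$, and consider
$$T(\lambda,\lambda')=\E\int_S\int_S\epsilon R_\epsilon(p,p')\,f(p')\,J(p)J(p')\,dA(x)\,dA(x').$$
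This function is invariant under the diagonal action of the M\"obius group. Any two points of $\D$ are exchanged by some M\"obius transformation, so $T$ is symmetric. Hence
$$[h_\epsilon]=\int_\D T(0,\cdot)\,\omega=\int_\D T(\cdot,0)\,\omega\leq[f].$$
Being bounded as well, $h_\epsilon$ is in $L^2$. Lemma \ref{lem:hodge} now gives
\begin{equation}
\label{eq:energy}
[|\partial h_\epsilon|^2]=\epsilon\big([fh_\epsilon]-[h_\epsilon^2]\big)\qquad\text{and}\qquad[|\beta-dd^c\psi_\epsilon|^2]=[h_\epsilon^2].
\end{equation}

{\bf The error is small.} We claim that $[h_\epsilon^2]\leq2C_1^2/\nu$ for some $\epsilon>0$. By \eqref{eq:f} and \eqref{eq:energy}, $[|\partial h_\epsilon|^2]\to0$ as $\epsilon\to0$. At $\lambda=0$ we have $|(h_\epsilon)_z|^2\leq\Omega_{11}|\partial h_\epsilon|^2$ and $|(h_\epsilon)_\lambda|^2\leq\Omega_{22}|\partial h_\epsilon|^2$. So \eqref{eq:det} shows that
\begin{equation}
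\label{eq:flat}
\langle|(h_\epsilon)_z|^2\rangle\to0\qquad\text{and}\qquad\langle|(h_\epsilon)_\lambda|^2\rangle\to0 .
\end{equation}

Let $m_\epsilon(S)=\int_Sh_\epsilon(x,0)\,dA$. Choose a sequence $\epsilon\to0$ along which $m_\epsilon$ converges weakly in $L^2(\mu)$ to some $m$, and along which the Dirichlet integral of $h_\epsilon(\cdot,0)$ tends to zero for almost every $S$. Since $S$ is connected, it is exhausted by connected compact subsurfaces. The Poincar\'e inequality on these, together with the bound $0\leq h_\epsilon\leq1/\sigma$, shows that
\begin{equation}
\label{eq:constant}
h_\epsilon(\cdot,0)-m_\epsilon(S)\to0\quad\text{in measure on $S$, for almost every $S$.}
\end{equation}
This is the step which uses connectedness. No rate of convergence is needed.

Next, $m_\epsilon$ is rotation invariant and $m_\epsilon(S_\lambda)=\int_Sh_\epsilon(x,\lambda)\,dA$. Integrating along the segment from $0$ to $\lambda$ and using the second limit in \eqref{eq:flat}, we get $\E|m_\epsilon(S_\lambda)-m_\epsilon(S)|\to0$. So $m$ is a bounded nonnegative invariant function. Lemma \ref{lem:leaf}, applied to the invariant measure $m\mu$ after normalization, gives $\langle m\Theta_{22}\rangle\leq C_1\langle m\rangle$. By \eqref{eq:constant} and dominated convergence,
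$$I:=\lim\,[fh_\epsilon]=\lim\,\langle\Omega_{22}h_\epsilon\rangle=\langle m\Omega_{22}\rangle\leq C_1\langle m(1+\chi)\rangle .$$

For a lower bound on $I$, fix $k>0$. By \eqref{eq:energy} and \eqref{eq:det},
$$[fh_\epsilon]\geq[h_\epsilon^2]\geq\big\langle h_\epsilon^2\,(1+\chi)\min(\rho^2,k)\big\rangle.$$
Let $\epsilon\to0$, using \eqref{eq:constant} and weak lower semicontinuity. Then let $k\to\infty$ and use \eqref{eq:GB}. We obtain
$$I\geq\tfrac\pi2\,\nu\,\langle m^2(1+\chi)\rangle .$$
Since $\langle1+\chi\rangle=2$, Cauchy--Schwarz combines the two bounds into
$$I^2\leq2C_1^2\,\langle m^2(1+\chi)\rangle\leq\frac{4C_1^2}{\pi\nu}\,I .$$
So $\limsup\,[h_\epsilon^2]\leq I\leq4C_1^2/(\pi\nu)$, which proves the claim.

{\bf The three entries.} Fix $\epsilon$ as in the claim, and put $\psi=\psi_\epsilon$ and $\eta=\beta-dd^c\psi$. By \eqref{eq:energy}, $\langle|\eta|^2J\rangle\leq2C_1^2/\nu$. Pointwise, $|\eta_{jk}|^2\leq\Omega_{jj}\Omega_{kk}|\eta|^2$. Where $\rho^2\leq\sigma$ we have $\Omega_{11}\leq2\sigma$, so \eqref{eq:det} gives
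$$\chi\,|\eta_{11}|^2\leq2\sigma|\eta|^2J\qquad\text{and}\qquad|\eta_{21}|^2\leq2|\eta|^2J.$$
In view of \eqref{eq:hessian}, these imply \eqref{eq:fiber} and \eqref{eq:mixed}. Finally $|\sL\psi|=|\eta_{22}|\leq f|\eta|J$ everywhere. So \eqref{eq:along} follows from Cauchy--Schwarz and \eqref{eq:f}.
\end{proof}

\section{Embedded disks}
\label{sect:disks}

In this section we prove Theorem \ref{thm:main}. We have no useful bound on the size of the function $\psi$ of Proposition \ref{prop:exact}, so both lemmas below are arranged to be independent of it. The first turns \eqref{eq:along} into a bound on first derivatives.

\begin{lemma}
\label{lem:pairs}
Let $\psi$ be a bounded smooth natural real function, and let $a>0$. With all functions evaluated at $\lambda=0$,
$$\E\int_S\int_S\frac{|\psi_\lambda(x)-\psi_\lambda(x')|^2}{\big(1+|\psi(x)-\psi(x')|/a\big)^{3/2}}\,dA(x)\,dA(x')\leq4a\,\langle|\sL\psi|\rangle .$$
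\end{lemma}

\begin{proof}
We may assume the right side is finite. Let $\Phi$ be an even function with $\Phi''(t)=\frac1{2a}(1+|t|/a)^{-3/2}$, so that $|\Phi'|\leq1$. Put $F(x,x',\lambda)=\psi(x,\lambda)-\psi(x',\lambda)$. Then
$$\sL\,\Phi(F)=(1-|\lambda|^2)^2\,\Phi''(F)\,|F_\lambda|^2+\Phi'(F)\,\sL F .$$
The function $\Phi(F)$ is bounded, and its mean over $S$, $x$ and $x'$ does not depend on $\lambda$. Of the two natural functions on the right, the first is nonnegative and the second is integrable. By \eqref{eq:jensen} and \eqref{eq:average}, their means add up to zero. The second has mean at most $2\langle|\sL\psi|\rangle$ in absolute value, because $S$ has unit area.
\end{proof}

The second lemma says that the three quantities we now control cannot all be small on a Euclidean disk. Let $B_t$ denote the closed disk of radius $t$ about $0\in\C$.

\begin{lemma}
\label{lem:local}
There is an absolute constant $c_0>0$ such that for all smooth functions $\psi:B_1\to\R$ and $\phi:B_1\to\C$,
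$$\int_{B_1}|\psi_{z\bar z}-1|^2+\int_{B_1}|\phi_{\bar z}-\psi_z|^2+\int_{B_1}\int_{B_1}\frac{|\phi(z)-\phi(z')|^2}{(1+|\psi(z)-\psi(z')|)^{3/2}}\geq c_0 .$$
\end{lemma}

\begin{proof}
Call the left side $\delta^2$, and assume $\delta\leq1$. For $\frac34\leq t\leq1$, let $K(t)=1+\osc_{B_t}\psi$, and let $a_t$ be the mean of $\phi$ on $B_t$. The third integral gives
\begin{equation}
\label{eq:phi}
\|\phi-a_t\|_{L^2(B_t)}\leq\delta\,K(t)^{3/4}.
\end{equation}

We first show that $K(\frac34)\leq C$. Write $\psi=\psi_1+\psi_2$, where
$$\psi_2(z)=\frac2\pi\int_{B_1}\log|z-z'|\;\psi_{z\bar z}(z')\,dA(z').$$
Then $\psi_1$ is harmonic in the open unit disk. Since $\|\psi_{z\bar z}\|_{L^2}\leq C$, the inequalities of Cauchy--Schwarz and Young give $\|\psi_2\|_{L^\infty(B_1)}+\|\nabla\psi_2\|_{L^2(B_1)}\leq C$.

Let $\frac34\leq t<t'\leq1$, and let $j$ be a standard radial mollifier of radius $t'-t$. On $B_t$, the mean value property gives
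$$(\psi_1)_z=j*(\psi_1)_z=j_{\bar z}*(\phi-a_{t'})+j*(\psi_z-\phi_{\bar z})-j*(\psi_2)_z .$$
We have $\|j\|_{L^2}\leq C(t'-t)^{-1}$ and $\|j_{\bar z}\|_{L^2}\leq C(t'-t)^{-2}$. Since $\psi_1$ is real, this formula and \eqref{eq:phi} bound its full gradient on $B_t$. We conclude that
$$K(t)\leq C\,(t'-t)^{-2}K(t')^{3/4}.$$
Apply this successively with $t_n=1-2^{-n-2}$. For every $n$ we get
$$\log K(\tfrac34)\leq\sum_{i<n}(\tfrac34)^i\log(C4^i)+(\tfrac34)^n\log K(1).$$
As $K(1)$ is finite, letting $n\to\infty$ gives $K(\frac34)\leq C$.

By \eqref{eq:phi}, we now have $\|\phi-a_{3/4}\|_{L^2(B_{3/4})}\leq C\delta$. Fix a smooth function $j$ of integral one, supported in the interior of $B_{3/4}$. Integrating by parts twice,
$$1=\int j\,(1-\psi_{z\bar z})+\int j_{\bar z}\,(\phi_{\bar z}-\psi_z)+\int j_{\bar z\bar z}\,(\phi-a_{3/4}).$$
Each term on the right is at most $C\delta$ in absolute value, so $\delta\geq1/C$.
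\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\sA$ be the event that the surface contains $N$ disjoint embedded disks of radius $r$. Assume $p=\mu(\sA)>0$, and put $s=r/4$. Since the area is one, $Ns^2\leq1$, and so
\begin{equation}
\label{eq:compare}
N^{3/2}s^7\leq Ns^4 .
\end{equation}

Fix a smooth M\"obius invariant kernel $k(\lambda,\lambda')\geq0$ with $\int k(\lambda,\cdot)\,\omega=1$, supported on pairs for which the identity map $S_\lambda\to S_{\lambda'}$ is $2$-bi-Lipschitz. The event $\sA$ is rotation invariant, so
$$\chi(\lambda)=\frac1p\int_\D k(\lambda,\lambda')\,\mathbf 1_\sA(S_{\lambda'})\,\omega(\lambda')$$
is a smooth natural function. It satisfies $\langle\chi\rangle=1$ and $\chi\leq1/p$. Set
$$\sigma=\frac{c_0\,\nu Ns^2}{2C_2}.$$
If $\sigma<s^{-2}$, then $\nu N^{3/2}s^7\leq2C_2/c_0$ by \eqref{eq:compare}, and the theorem holds because $p\leq1$. So assume $\sigma\geq s^{-2}$, and let $\psi$ be given by Proposition \ref{prop:exact}.

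Suppose $S$ is a surface with $\chi(0)>0$. Then $S$ contains $N$ disjoint embedded disks of radius $2s$. On each concentric disk $D$ of radius $s$ we have $\rho^2\leq s^{-2}\leq\sigma$, by \eqref{eq:schwarz}. Using a coordinate centered on $D$, apply Lemma \ref{lem:local} to the functions $s^{-2}\psi(sz,0)$ and $s^{-2}\psi_\lambda(sz,0)$. This gives
$$c_0\leq\frac1{s^2}\int_D|\psi_{z\bar z}-1|^2+\frac1{s^4}\int_D|\psi_{\lambda\bar z}-\psi_z|^2+\frac1{s^8}\int_D\int_D\frac{|\psi_\lambda(x)-\psi_\lambda(x')|^2}{(1+|\psi(x)-\psi(x')|/s^2)^{3/2}} .$$
Sum over the $N$ disks. Enlarge the domain of the first two integrals to $\{\rho^2\leq\sigma\}$, and that of the third to $S\times S$. Then multiply by $\chi(0)$ and take expectations, using $\chi\leq1/p$ in the last two terms. By Proposition \ref{prop:exact} and Lemma \ref{lem:pairs} with $a=s^2$,
$$c_0N\leq\frac{C_2\,\sigma}{\nu s^2}+\frac{C_2}{p\,\nu s^4}+\frac{4C_2}{p\,s^6\sqrt{\sigma\nu}} .$$
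The first term on the right equals $c_0N/2$. Therefore
$$p\leq\frac{C}{\nu Ns^4}+\frac{C}{\nu N^{3/2}s^7},$$
and the theorem follows from \eqref{eq:compare}.
\end{proof}

\section{Further proofs}
\label{sect:proofs}

We now deduce the remaining statements of the introduction, apart from Proposition \ref{prop:sharp}.

\begin{proof}[Proof of Theorem \ref{thm:distance} (Singularities are nearby)]
Let $\PP$ denote probability when $S$ is chosen by $\mu$ and $x\in S$ is chosen by area.

We begin with the embedded radius. Let $a(S)$ be the area of $\{\er>2r\}$. Take a maximal family of disjoint disks of radius $r$ centered in this set. The concentric disks of radius $2r$ are embedded and cover the set, so the family has at least $a(S)/(4\pi r^2)$ members. Theorem \ref{thm:main} gives $\mu\{a(S)\geq t\}\leq C/(\nu r^4t^{3/2})$. Integrating the minimum of this bound and $1$ over $t>0$, and renaming $r$, we find that
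\begin{equation}
\label{eq:embedded}
\PP(\er\geq r)\leq C(\nu r^4)^{-2/3}\qquad\text{for all }r>0 .
\end{equation}

The immersed radius can be much larger than the embedded radius only inside a thin cylinder. Consider an oriented primitive closed geodesic through $x$, with holonomy $y$. Let $w$ be the distance from $x$ to the boundary of its maximal cylinder, and put $b=|y|w$. The number $b$ is unchanged by the action of $G$. If $|y|\leq w$, then $\er(x)\geq|y|/2$. At most two oriented geodesics through $x$ satisfy $|y|\leq w$, because a closed geodesic through $x$ in another direction has length at least $2w$.

The expected number of these geodesics defines a measure in the variables $(b,y)$. For $b$ in any Borel set bounded away from zero, the resulting measure in $y\in\C\smallsetminus\{0\}$ is $G$-invariant and is finite near the origin, so it is a multiple of Lebesgue measure. Thus our measure is the product of some measure $M(db)$ with Lebesgue measure. Counting the geodesics with $|y|^2\leq b$, and then those with $b\geq r^2$ and $r/2\leq|y|\leq r$, gives
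\begin{equation}
\label{eq:siegel}
\pi\int b\,dM\leq2\qquad\text{and}\qquad\tfrac34\pi r^2\,M\big([r^2,\infty)\big)\leq2\,\PP(\er\geq r/4).
\end{equation}

Now let $R\geq4r$, and suppose $\ir(x)>R$ while $\er(x)<r$. The immersion $\iota:B_R\to S$ centered at $x$ identifies two points which differ by a vector $y_0$ with $0<|y_0|\leq2r$. By analytic continuation, $\iota(z+y_0)=\iota(z)$ whenever both sides are defined. So $x$ lies on a closed geodesic with $|y|\leq2r$ and $w\geq R/2$, and hence with $|y|\leq2\min(r,b/R)$. The probability of this is at most
$$4\pi\int\min\Big(r^2,\frac{b^2}{R^2}\Big)dM\leq4\pi r^2M\big([r^2,\infty)\big)+\frac{4\pi r^2}{R^2}\int b\,dM .$$
Together with \eqref{eq:embedded} and \eqref{eq:siegel}, this shows
$$\PP(\ir>R)\leq C(\nu r^4)^{-2/3}+C(r/R)^2 .$$
For $t\geq12$ take $R=t\nu^{-1/4}$ and $r=t^{3/7}\nu^{-1/4}$. We get $\PP(\ir>t\nu^{-1/4})\leq Ct^{-8/7}$. Integrating in $t$ proves the theorem.
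\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trajectories} (Teichm\"uller trajectories)]
Chaika and Eskin \cite{CE} proved that for every $S$ there is a $G$-invariant probability measure $\mu$ on its stratum such that, for almost every $\theta$, the trajectory $g^tk_\theta S$ equidistributes with respect to $\mu$. Let $\sA$ be the closure in the stratum of the set of surfaces containing an embedded disk of radius $r$. The visits of the trajectory to $\sA$ have upper density at most $\mu(\sA)$. Every surface in $\sA$ contains an embedded disk of radius $r/2$ and has complexity at least $g$. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattice} (One disk bounds the genus)]
Let $\mu$ be the distribution of $AS$ for Haar random $A\Gamma\in G/\Gamma$, and let $U=\{A\in G:\|A\|\leq2\}$. For $A\in U$, the surface $AS$ contains an embedded disk of radius $r/2$. The projection $U\to G/\Gamma$ is at most $n(\Gamma)$-to-one. So Theorem \ref{thm:main} gives
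$$\frac{\mathrm{vol}(U)}{n(\Gamma)\,\mathrm{vol}(G/\Gamma)}\leq\frac{C}{\nu r^7}$$
for every finite $\nu$ with $1\leq\nu\leq\nu(S)$. This is the stated inequality. It confines $S$ to finitely many strata, and each stratum contains only finitely many unit area surfaces with Veech group $\Gamma$ by \cite{SW2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:infinite} (Infinite type)]
The event $\{\nu(S)=\infty\}$ is invariant. If it has positive measure, condition on it. Theorem \ref{thm:main} then applies for every finite $\nu$, so for each $r>0$ almost no surface contains an embedded disk of radius $r$. This is absurd, since every surface contains some disk. The statement about Veech groups follows from the second example in \S\ref{sect:measures}. It also covers forms with zeros, because deleting the zeros preserves the area, the affine symmetries and infinite topological type.
\end{proof}

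\section{Examples of roomy surfaces}
\label{sect:examples}

\subsection{Regular polygons}
A regular polygon contains a large disk no matter how many sides it has. The associated Teichm\"uller curves attain the rate in Theorem \ref{thm:main}.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $n=2g$. Let $S$ be the regular $2n$-gon of unit area, with opposite sides identified and the vertex deleted. It has genus $g$ and complexity $\nu=n-1$, and it contains an embedded disk of radius $\frac12$. By Veech's work \cite{Veech}, $V(S)/\{\pm I\}$ is the $(n,\infty,\infty)$ triangle group, and $S$ lies over the cone point of order $n$. Let $\mu$ be the invariant probability measure on its orbit.

In curvature $-1$, the Teichm\"uller curve is the double of a triangle with angles $\pi/n,0,0$, and its area is $2\pi(n-1)/n$. The distance $\ell$ from the finite vertex of this triangle to the opposite side satisfies
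$$\cosh\ell=\frac1{\sin(\pi/2n)}\geq\frac1{\sin(\pi/8)}>\frac{17}8=\cosh(\log4).$$
So the ball of radius $\log4$ about the cone point has area $\frac{2\pi}n\cdot\frac98$. The surfaces over this ball are those of the form $AS$ with $\|A\|\leq2$, and each contains an embedded disk of radius $\frac14$. They have measure $\frac9{8(n-1)}\geq\frac1\nu$.
\end{proof}

These examples also show that the factor $n(\Gamma)$ cannot be dropped from Corollary \ref{cor:lattice}. Their covolumes are bounded and $r=\frac12$, while the complexity tends to infinity.

\subsection{Punctured tori}
Remove the $k$-torsion points from the square torus. The resulting surface has Veech group $\SL(2,\Z)$ and complexity $k^2$. So a lattice alone does not bound the complexity, and the disk in Corollary \ref{cor:lattice} is needed. The largest embedded disks here have radius comparable to $1/k$. Hence the optimal power of $1/r$ in Corollary \ref{cor:lattice} lies between $2$ and $7$.

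\end{document}
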